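\documentclass[12pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\mods}[1]{\,(\mathrm{mod}\,{#1})}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title[Non-vanishing in toroidal families of arbitrary rank]{Non-vanishing of central values in toroidal families of arbitrary rank}
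\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that arbitrarily many Dirichlet $L$-functions in a toroidal family are simultaneously non-zero at the central point for a positive proportion of the family, with every Gauss sum in a prescribed sector. For almost all moduli this holds whenever the exponent vectors are distinct up to sign and no four of them are proportional. For prime moduli it holds when the fourth powers of the associated linear forms are linearly independent. The main ingredients are a mollifier spread over many scales and the Gowers uniformity of a single mollified central value.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X_q$ be the group of Dirichlet characters modulo $q$ and let $A$ be an integer matrix with non-zero rows $\ba_1,\dots,\ba_k\in\ZZ^r$. For $\bm\chi\in X_q^r$ and $\ba\in\ZZ^r$ write $\bm\chi^{\ba}=\chi_1^{a_1}\cdots\chi_r^{a_r}$. Fouvry, Kowalski and Michel \cite{FKM} proposed to study the \emph{toroidal families} of central values
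\begin{equation}\label{eq:family}
\prod_{j=1}^kL(\eta_j\bm\chi^{\ba_j},\tfrac12),\qquad \bm\chi\in X_q^r,
\end{equation}
where $\eta_1,\dots,\eta_k\in X_q$ are given. For $q$ prime they evaluated the average of $L(\chi^a,\frac12)L(\chi^b,\frac12)$. Berta and zur Verth \cite{BV} showed that this product is non-zero for a positive proportion of $\chi$, even if the Gauss sum of $\chi$ is confined to a sector. For three factors, Fouvry, Kowalski, Michel and Sawin \cite{FKMS} obtained $\gg q/(\log q)^{12}$ non-zero values.

These results come from estimating the average of \eqref{eq:family}. The family has about $q^r$ members and the product has conductor about $q^k$. When $k$ is large compared to $r$, that average is far out of reach. In this paper we prove non-vanishing without it, for arbitrarily large $k$ and already in rank $r=2$.

If $\chi$ is induced by the primitive character $\chi^*$, its angle $\theta(\chi)\in(-\pi,\pi]$ is the argument of the Gauss sum of $\chi^*$. For intervals $I_1,\dots,I_k\subset(-\pi,\pi]$ of positive length we put
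\[
E(A;q,\mathbf I,\bm\eta)=\bigl|\{\bm\chi\in X_q^r:\ L(\eta_j\bm\chi^{\ba_j},\tfrac12)\neq0\text{ and }\theta(\eta_j\bm\chi^{\ba_j})\in I_j\text{ for all }j\}\bigr|.
\]
Let $\omega_M(q)$ be the number of primes $p\equiv1\mods M$ dividing $q$ exactly once.

\begin{thm}\label{thm:main}
Suppose that $\ba_i\neq\pm\ba_j$ for $i\neq j$ and that no line through the origin contains four rows of $A$. There are an integer $M=M(A)$ and constants $c=c(A,\mathbf I)>0$ and $n_0=n_0(A,\mathbf I)$ such that
\begin{equation}\label{eq:main}
E(A;q,\mathbf I,\bm\eta)\geq c\,\varphi(q)^r
\end{equation}
for every $q$ with $\omega_M(q)\geq n_0$ and every $\bm\eta\in X_q^k$. In particular \eqref{eq:main} holds for a set of moduli of density one.
\end{thm}

The last assertion follows from the divergence of $\sum_{p\equiv1\mods M}1/p$. For prime moduli we need a stronger hypothesis.

\begin{thm}\label{thm:prime}
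Suppose that the polynomials $(\ba_1\cdot\mathbf x)^4,\dots,(\ba_k\cdot\mathbf x)^4$ are linearly independent. There is $c=c(A,\mathbf I)>0$ such that \eqref{eq:main} holds for every sufficiently large prime $q$ and every $\bm\eta\in X_q^k$.
\end{thm}

A generic matrix satisfies this hypothesis as long as $k\leq\binom{r+3}4$. Since $L(\bar\chi,\frac12)$ is the complex conjugate of $L(\chi,\frac12)$, the two theorems contain the following examples.

\begin{cor}\label{cor:examples}
Fix $B\geq1$ and $r\geq1$.
\begin{enumerate}
\item For almost all $q$, a positive proportion of the pairs $(\chi,\psi)\in X_q^2$ satisfy $L(\chi^a\psi^b,\frac12)\neq0$ for all coprime integers $a,b\in[-B,B]$.
\item For almost all $q$, a positive proportion of the $\bm\chi\in X_q^r$ satisfy $L(\prod_{i\in J}\chi_i,\frac12)\neq0$ for all non-empty $J\subset\{1,\dots,r\}$.
\item If only the sets with $|J|\leq4$ are considered, then \textup{(2)} holds for all large primes $q$.
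\end{enumerate}
\end{cor}

\begin{rem}
These statements do not follow from any proportion of non-vanishing smaller than one for a single $L$-function. If $u$ is a unit of large order modulo $q$, the set of $\chi$ with $|\arg\chi(u)|>2\pi/r$ has density about $1-2/r$. By the pigeonhole principle it never contains all the products in Corollary \ref{cor:examples}(2).
\end{rem}

\begin{rem}
Theorem \ref{thm:precise} below also allows some longer strings of proportional rows, such as $\chi,\chi^2,\chi^3,\chi^4$, or any finite set of powers $\chi^{2^i3^j}$. It does not cover $\chi,\chi^2,\chi^3,\chi^5$. Theorem \ref{thm:prime} excludes proportional rows altogether, so for prime moduli it complements \cite{BV} and \cite{FKMS}. We obtain no asymptotic formula for the average of \eqref{eq:family}, and our constants $c$ are very small.
\end{rem}

We mention some further related work. For a single $L$-function, Iwaniec and Sarnak \cite{IS} obtained the proportion $1/3$ by mollification, and Khan, Mili\'cevi\'c and Ngo \cite{KMN} reached $5/13$ for prime moduli. Earnst \cite{Ea} treated one $L$-function with angular restrictions. Zacharias \cite{Za} proved simultaneous non-vanishing of three twisted Dirichlet $L$-functions, and Bui, Florea and Milinovich handle four under the Generalized Riemann Hypothesis (see \cite{BFM}). Closest to our setting, Bettin \cite{Be} and Nordentoft \cite{No} evaluated moments with arbitrarily many factors over families cut out by one relation such as $\chi_1\cdots\chi_k=1$, for which $r=k-1$. Nordentoft deduced simultaneous non-vanishing for that family.

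Our strategy is to treat one $L$-function at a time. We construct a mollifier $W$ such that
\[
L(\chi,\tfrac12)W(\chi)=1+F(\chi)+R(\chi),
\]
where $R$ is small in mean square and $F$ is built from Gauss sums and Dirichlet polynomials of length less than $q^{1/2}$. A mollifier of Selberg's type leaves a remainder $R$ of constant size. We make it small by averaging over many lengths. The fourth moment of $F$ can then be computed, and we show that
\[
F(\chi)\overline{F(\chi\psi_1)F(\chi\psi_2)}F(\chi\psi_1\psi_2)
\]
is small on average when $\psi_1$ and $\psi_2$ run over large groups of characters of two different prime orders. For such groups this one estimate controls the Gowers norms of all orders. A relation of this kind between uniformity norms and cut norms on groups of coprime orders was found by Candela, Gonz\'alez-S\'anchez and Szegedy \cite{CGS} using nilspaces; see also the inverse theorem of Jamneshan, Shalom and Tao \cite{JST}. We need a variant, for which we give an elementary proof. A transference argument in the style of Green and Tao \cite{GT} finishes the proof. For prime moduli such subgroups do not exist. There we prove uniformity of order four directly and apply Altman's solution \cite{Al} of the Gowers--Wolf conjecture.

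The sections are organized as follows.
\begin{itemize}
\item In Section \ref{s:afe} we derive an approximate functional equation that is smooth on the logarithmic scale.
\item In Section \ref{s:mean} we compute second and fourth moments of mollified Dirichlet polynomials.
\item In Section \ref{s:box} we show that one box norm controls the toroidal averages.
\item In Section \ref{s:hyp} we bound that box norm, using Katz's estimate for hypergeometric sums.
\item In Section \ref{s:prime} we prove the corresponding statements for prime moduli.
\item In Section \ref{s:moll} we construct the mollifier and deduce both theorems.
\end{itemize}

\subsection*{Notation}
We write $\LL=\log q$ and $e(x)=e^{2\pi ix}$, and $\tau$ is the divisor function. The trivial character is $\chi_0$, and $\chi(-1)=(-1)^{t(\chi)}$ with $t(\chi)\in\{0,1\}$. For $\chi$ modulo $d$ we put $\varepsilon(\chi)=d^{-1/2}\sum_{x\mods d}\chi(x)e(x/d)$. For $\kappa<0$, $\varepsilon^\kappa$ means $\bar\varepsilon^{|\kappa|}$. For $d\mid q$ we regard $X_d$ as a subgroup of $X_q$. The subgroup of $g$-th powers in $X_q$ is $X_q^{(g)}$.

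The symbol $\EE$ denotes an average or an expectation, and $\|f\|_p=(\EE|f|^p)^{1/p}$. A function is \emph{$1$-bounded} if $|f|\leq1$. On a finite abelian group we put $\Delta_hf(x)=f(xh)\overline{f(x)}$, and $\widehat f(u)=\EE f\bar u$ for a character $u$ of the group. The characters of $X_q$ are identified with the units modulo $q$.

\section{The approximate functional equation}\label{s:afe}

\begin{lem}\label{lem:afe}
Fix a smooth function $w\colon\RR\to\RR$ with $w=1$ on $(-\infty,\frac12]$ and $w=0$ on $[\frac23,\infty)$, and put $\check w(x)=1-w(1-x)$. Let $\chi$ be primitive of conductor $q^*$, where $q^{1-o(1)}\leq q^*\leq q$. Then
\[
L(\chi,\tfrac12)=\sum_{n\geq1}\frac{\chi(n)}{\sqrt n}w\Bigl(\frac{\log n}{\LL}\Bigr)+i^{-t(\chi)}\varepsilon(\chi)\sum_{n\geq1}\frac{\bar\chi(n)}{\sqrt n}(\check w+w')\Bigl(\frac{\log n}{\LL}\Bigr)+O(q^{-1}),
\]
where $w'$ denotes a smooth real error function depending only on $w,q,q^*,t(\chi)$. It vanishes on $[\frac23,\infty)$, and it tends to $0$ with all its derivatives, locally uniformly, as $q\to\infty$.
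\end{lem}

\begin{proof}
Put $\widetilde w(z)=-\int e^{zx}\,dw(x)$. This function is entire, decays rapidly in vertical strips and satisfies $\widetilde w(0)=1$. The first sum in the statement equals
\[
\frac1{2\pi i}\int_{(1)}L(\chi,\tfrac12+s)\widetilde w(s\LL)\frac{ds}s.
\]
We move the contour to $\Re s=-1$, picking up the residue $L(\chi,\frac12)$, and replace $s$ by $-s$. With $t=t(\chi)$, the functional equation reads
\[
L(\chi,\tfrac12-s)=i^{-t}\varepsilon(\chi)(q^*)^s\gamma(s)L(\bar\chi,\tfrac12+s),\qquad \gamma(s)=\pi^{-s}\frac{\Gamma(\frac{1/2+s+t}2)}{\Gamma(\frac{1/2-s+t}2)}.
\]
We obtain the stated formula without error term and with $\check w+w'$ replaced by
\[
V(x)=\frac1{2\pi i}\int_{(\sigma)}\gamma(z/\LL)\,\widetilde w(-z)\exp\Bigl(z\Bigl(\frac{\log q^*}{\LL}-x\Bigr)\Bigr)\frac{dz}z,
\]
where $\sigma>0$ is arbitrary.

Take $\sigma=1$. By dominated convergence $V\to\check w$ with all derivatives, locally uniformly. Next take $\sigma=20\LL$. We have $\widetilde w(-z)\ll_j e^{-\sigma/2}(1+|z|)^{-j}$ and $\gamma(z/\LL)\ll(1+|z|)^{20}$, so $V(x)\ll q^{20(1/2-x)}$. At the cost of an error $O(q^{-1})$ we may therefore multiply $V$ by a fixed smooth function equal to $1$ for $x\leq\frac35$ and to $0$ for $x\geq\frac23$. This does not change the limit $\check w$.
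\end{proof}

\section{Mean values of Dirichlet polynomials}\label{s:mean}

From now on $q$ tends to infinity along a sequence, in one of two settings.

\subsection*{Setting (C)}
Fix an integer $g\geq1$, distinct primes $\ell_1,\ell_2$ and a multiple $M$ of $g\ell_1\ell_2$. Assume that $\omega=\omega_M(q)\to\infty$, and let $Y$ be any coset of $X_q^{(g)}$. List the primes counted by $\omega$ in increasing order, skip the first $\lfloor\omega^{1/2}\rfloor$, and let $q_1$ be the product of the next $n=\lfloor\omega^{1/4}\rfloor$. Then
\begin{equation}\label{eq:q1}
n\to\infty,\qquad\sum_{p\mid q_1}\frac1p\to0,\qquad q_1=q^{o(1)}.
\end{equation}
For $\nu=1,2$ put
\[
H_\nu=\{\psi\in X_{q_1}:\psi^{\ell_\nu}=1\},\qquad H=H_1H_2.
\]
Then $H_\nu\simeq(\ZZ/\ell_\nu\ZZ)^n$ and $H\subset X_q^{(g)}$.

Write $q=q_1q_2$ and accordingly $Y=Y_1\times Y_2$. Let $Y_1^\circ$ be the set of characters in $Y_1$ whose component $\chi_p$ at each $p\mid q_1$ satisfies $\chi_p^{\ell_1\ell_2}\neq1$. Let $Y_2(d)$ be the set of characters of conductor $d$ in $Y_2$. We call $Y_1^\circ\times Y_2(d)$ a \emph{block} if
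\[
|Y_2(d)|\geq\frac{|Y_2|}{\tau(q)\log q}.
\]
By \eqref{eq:q1}, the blocks cover all but $o(|Y|)$ elements of $Y$. Each block is a union of cosets of $H$, and its members have the same conductor $q^*=q_1d$. Since $|Y_2|=q^{1-o(1)}$, we have $d\geq|Y_2(d)|=q^{1-o(1)}$.

\subsection*{Setting (P)}
Here $q$ is prime and $Y=X_q$. We use the same notation with $g=q_1=1$. The only block is $X_q\smallsetminus\{\chi_0\}$.

\medskip
In both settings \emph{we identify a character in a block with the primitive character inducing it}. This does not affect the vanishing of the central value. All estimates are uniform in the block.

\begin{lem}\label{lem:orth}
Fix $\lambda>0$. Let $c(U,V)\ll q^{o(1)}(UV)^{-1/2}$ be supported on positive integers with $UV\leq q^{2-\lambda}$ and $(UV,d)=1$. For every block,
\[
\EE_{\chi\in Y_2(d)}\sum_{U,V}c(U,V)\chi(U)\bar\chi(V)=\sum_Uc(U,U)+o(1).
\]
\end{lem}

\begin{proof}
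By M\"obius inversion,
\[
\sum_{\chi\in Y_2(d)}\chi(U)\bar\chi(V)=\sum_{d'\mid d}\mu(d/d')\sum_{\chi\in Y_2\cap X_{d'}}\chi(U)\bar\chi(V).
\]
The inner sum has modulus at most $d'$. Its range is invariant under $X_{d'}^{(g)}$, so it vanishes unless $U\equiv\zeta V\mods{d'}$ for some $\zeta$ with $\zeta^g\equiv1\mods{d'}$. There are $q^{o(1)}$ pairs $(d',\zeta)$.

Fix one of them and count the solutions with $U\leq N_1$, $V\leq N_2$, $U\neq V$ and $(UV,d')=1$. They lie in a lattice of covolume $d'$. If two of them are linearly independent, there are $O(N_1N_2/d')$ solutions. Otherwise they are all multiples of one pair $(a,b)$ of coprime positive integers with $a\neq b$. Then $a^g\equiv b^g\mods{d'}$, so $ab\geq d'^{1/g}$, and the number of solutions is at most
\[
\min(N_1/a,N_2/b)\leq(N_1N_2)^{1/2}d'^{-1/(2g)}.
\]
Summing over dyadic ranges, we see that the terms $U\neq V$ contribute
\[
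\ll q^{-1+o(1)}\max_{d'\leq q}\bigl(q^{1-\lambda/2}+d'^{\,1-1/(2g)}\bigr)=o(1).\qedhere
\]
\end{proof}

A \emph{weight} is a smooth function $G\colon\RR^2\to\RR$ that vanishes if $x\geq\frac23$ or $y\geq\frac1{10}$. We define
\[
D_G^+(\chi)=\sum_{m,n\geq1}\frac{\mu(m)\chi(m)\chi(n)}{\sqrt{mn}}\,G\Bigl(\frac{\log n}\LL,\frac{\log m}\LL\Bigr),
\]
and we define $D_G^-$ by the same formula with $\bar\chi(n)$ in place of $\chi(n)$. A weight is \emph{short} if, for some $\lambda>0$ and all $x,y\geq0$,
\begin{equation}\label{eq:short}
G(x,y)=1\ \text{ when }x+y\leq\lambda,\qquad G(x,y)=0\ \text{ when }x+y\geq\tfrac12-\lambda.
\end{equation}

To a block $\mathcal B$ we attach a random completely multiplicative function $\ff$. The values $\ff(p)$ are independent and uniform on the unit circle for $p\nmid q^*$, $p\leq e^q$, and are zero for the other primes. The cut at $e^q$ only serves to make Euler products finite. Lemma \ref{lem:orth} and the divisor bound give, uniformly for bounded weights,
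\begin{equation}\label{eq:second}
\EE_{\chi\in\mathcal B}|D_G^\pm(\chi)|^2=\EE|D_G^\pm(\ff)|^2+o(1).
\end{equation}
If $G$ is a fixed short weight and $D$ is one of $D_G^+$, $D_G^-$, $D_G^+-1$, they also give in Setting (C)
\begin{equation}\label{eq:fourth}
\EE_{\chi_2\in Y_2(d)}\Delta_{\psi_1}\Delta_{\psi_2}D(\chi_1\chi_2)=\EE\,\Delta_{\psi_1}\Delta_{\psi_2}D(\ff)+o(1),
\end{equation}
uniformly in $\chi_1\in Y_1^\circ$ and $\psi_\nu\in H_\nu$. Note that $\chi_1$ disappears on the diagonal $U=V$.

The next lemma uses the Fourier representation of smooth sieve weights, as in \cite[Appendix D]{GT}.

\begin{lem}\label{lem:model}
Let $G$ be a weight.
\begin{enumerate}
\item There is an absolute constant $B$ such that $\EE|D_G^\pm(\ff)|^4\ll\|G\|_{C^B([-1,1]^2)}^4$, with an absolute implied constant.
\item For fixed $G$,
\[
\EE|D_G^+(\ff)-G(0,0)|^2=\int_0^\infty\!\!\int_0^\infty|(\partial_x-\partial_y)G|^2\,dx\,dy+o(1).
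\]
\item For fixed $G$, in Setting \textup{(C)},
\[
\EE_{\psi_1\in H_1,\psi_2\in H_2}\,\EE\,\Delta_{\psi_1}\Delta_{\psi_2}\bigl(D_G^+-G(0,0)\bigr)(\ff)=o(1).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Only the values of $G$ for $x,y\geq0$ matter, so we may assume that $G$ is supported in $[-1,1]^2$. Fourier inversion applied to $e^{x+y}G$ gives
\[
G(x,y)=\int_{\RR^2}h(\mathbf s)e^{-ax-by}\,d\mathbf s,\qquad a=1+is_1,\quad b=1+is_2,
\]
where $h(\mathbf s)\ll_B\|G\|_{C^B}(1+|\mathbf s|)^{-B}$ and $\int h=G(0,0)$. Hence $D_G^\pm(\ff)=\int h(\mathbf s)Z^\pm_{a,b}(\ff)\,d\mathbf s$, where
\[
Z^+_{a,b}(\ff)=\prod_p\frac{1-\ff(p)p^{-1/2-b/\LL}}{1-\ff(p)p^{-1/2-a/\LL}}=\prod_p(1+z_p),\qquad z_p=\frac{\ff(p)c_pp^{-1/2}}{1-\ff(p)p^{-1/2-a/\LL}},
\]
with $c_p=p^{-a/\LL}-p^{-b/\LL}$. The product $Z^-_{a,b}$ has $\overline{\ff(p)}$ in the denominator, so $|Z^-_{a,b}|=|Z^+_{\bar a,b}|$.

(1) We have $\EE z_p=0$ and $z_p\ll|c_p|p^{-1/2}$, so $\EE|1+z_p|^4=1+O(|c_p|^2/p)$. Moreover
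\[
|c_p|\leq p^{-1/\LL}\min\bigl(2,|s_1-s_2|\log p/\LL\bigr),
\]
and Mertens' estimates give $\sum_p|c_p|^2/p\ll\log(2+|\mathbf s|)$. Thus $\EE|Z^\pm_{a,b}|^4\leq(2+|\mathbf s|)^{O(1)}$, and Minkowski's inequality proves (1).

By this bound, H\"older's inequality and dominated convergence, we may fix the Fourier variables in the proofs of (2) and (3). So fix pairs $(a_\omega,b_\omega)$ for $\omega\in\{0,1\}^2$. Write $\psi^\omega=\psi_1^{\omega_1}\psi_2^{\omega_2}$, and call $\omega$ even or odd according to the parity of $\omega_1+\omega_2$. Let $Z_\omega$ be $Z^+_{a_\omega,b_\omega}(\ff\psi^\omega)$ for even $\omega$, and its conjugate for odd $\omega$. With $\rho_p=p^{-1/\LL}\log p/\LL$ we have
\[
c_{p,\omega}\ll\rho_p\ll1,\qquad\sum_p\rho_p^2p^{-1}\ll1,\qquad\sum_p\rho_p^2p^{-3/2}=o(1).
\]
Each $z_p$ is a power series in $\ff(p)$ without constant term, and equals $\ff(p)c_pp^{-1/2}+O(\rho_p/p)$. Taking expectations prime by prime, we find for every $\Omega\subset\{0,1\}^2$ that
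\begin{equation}\label{eq:euler}
\EE\prod_{\omega\in\Omega}Z_\omega=\exp\Bigl(\sum_{\substack{\omega\in\Omega\text{ even}\\\omega'\in\Omega\text{ odd}}}\ \sum_{p\nmid q^*}\psi^{\omega-\omega'}(p)\frac{c_{p,\omega}\overline{c_{p,\omega'}}}p\Bigr)+o(1).
\end{equation}

(2) Apply \eqref{eq:euler} with two factors and trivial $\psi_1,\psi_2$. The primes dividing $q^*$ can be restored to the sum with an error $O(1/\LL)$, since each contributes $O(\LL^{-2})$. By Mertens' theorem the sum then tends to
\[
\int_0^\infty(e^{-ax}-e^{-bx})(e^{-\bar a'x}-e^{-\bar b'x})\frac{dx}x,
\]
whose exponential is $(a+\bar b')(\bar a'+b)/((a+\bar a')(b+\bar b'))$. As $\EE Z^+=1$, we obtain
\[
\EE(Z^+_{a,b}-1)\overline{(Z^+_{a',b'}-1)}\longrightarrow\frac{(a-b)(\bar a'-\bar b')}{(a+\bar a')(b+\bar b')}.
\]
Write the reciprocal of the denominator as $\int_0^\infty\int_0^\infty e^{-(a+\bar a')x-(b+\bar b')y}\,dx\,dy$ and integrate against $h(\mathbf s)\overline{h(\mathbf s')}$. This gives (2).

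(3) Each character $\psi^{\omega-\omega'}$ in \eqref{eq:euler} is $\psi_1^{\pm1}$ or $\psi_2^{\pm1}$. By the Brun--Titchmarsh inequality, the sum of $\rho_p^2/p$ over the primes $p>q_1^2$ in a reduced class modulo $q_1$ is $O(1/\varphi(q_1))$. The sum over all $p\leq q_1^2$ is $O((\log q_1/\LL)^2)$. By orthogonality on $H_\nu$,
\[
\EE_{\psi\in H_\nu}\Bigl|\sum_{p\nmid q^*}\psi(p)\frac{c_{p,\omega}\overline{c_{p,\omega'}}}p\Bigr|^2\ll\frac1{|H_\nu|}+\Bigl(\frac{\log q_1}\LL\Bigr)^2=o(1).
\]
The exponent in \eqref{eq:euler} is bounded, so the average of \eqref{eq:euler} over $\psi_1,\psi_2$ is $1+o(1)$ for every $\Omega$. Expanding $\prod_\omega(Z_\omega-1)$ proves (3).
\end{proof}

\section{Box norms along subgroups of coprime orders}\label{s:box}

\subsection{Box norms and dual functions}
Let $K_1,\dots,K_s$ be subgroups of a finite abelian group, with $s\geq2$, and let $Y$ be a subset invariant under all of them. The box norm of $f\colon Y\to\CC$ is defined by
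\[
\|f\|_{K_1,\dots,K_s}^{2^s}=\EE_{x\in Y}\EE_{h_1\in K_1,\dots,h_s\in K_s}\Delta_{h_1}\cdots\Delta_{h_s}f(x).
\]
If all the $K_i$ are the whole group, this is the Gowers norm $\|f\|_{U^s}$. We use three standard consequences of the Cauchy--Schwarz inequality (see \cite[Appendix B]{GT} and \cite{Ku}). Here $h^\omega=h_1^{\omega_1}\cdots h_s^{\omega_s}$.
\begin{itemize}
\item[(B1)] We have $|\EE_{x,h}\prod_{\omega\in\{0,1\}^s}f_\omega(xh^\omega)|\leq\prod_\omega\|f_\omega\|_{K_1,\dots,K_s}$.
\item[(B2)] The norm does not decrease when a group is added to the list or is replaced by a subgroup.
\item[(B3)] If $b_i$ is $1$-bounded and $K_i$-invariant for each $i$, then $|\EE fb_1\cdots b_s|\leq\|f\|_{K_1,\dots,K_s}$.
\end{itemize}

Let $\DD$ be the convex hull of the \emph{dual functions} $x\mapsto\EE_h\prod_{\omega\neq0}f_\omega(xh^\omega)$, where the $f_\omega$ are $1$-bounded. Put
\[
\|F\|_\DD=\max_{\phi\in\DD}|\EE F\phi|.
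\]
By (B1) and by the definition, for arbitrary $F$ and $1$-bounded $f$ we have
\begin{equation}\label{eq:dual}
\|F\|_\DD\leq\|F\|_{K_1,\dots,K_s},\qquad\|f\|_{K_1,\dots,K_s}^{2^s}\leq\|f\|_\DD.
\end{equation}
The set $\DD$ is compact, is stable under conjugation and contains the constants of modulus at most $1$. It is also stable under products. Indeed, the product of the dual functions of $(f_\omega)$ and $(f'_\omega)$ is the average over $t\in\prod K_i$ of the dual functions of the families $x\mapsto f_\omega(x)f'_\omega(xt^\omega)$.

In Setting (C) we take $(K_i)=(H_1,H_2)$ in the definition of $\DD$. In Setting (P) we take four copies of $X_q$. In both cases $\chi\mapsto\chi(-1)$ lies in $\DD$, because it is its own dual function.

\subsection{Coprime orders}
The device of passing to a dual function in the next proof is familiar from work of Peluse \cite{Pe} and Manners \cite{Ma}.

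\begin{prop}\label{prop:coprime}
Let $H_2$ have prime exponent $\ell$, let $H_1$ have order prime to $\ell$, and let $Y$ be a union of cosets of $H=H_1H_2$. For $s\geq0$ and $\delta>0$ there is $\delta'=\delta'(\ell,s,\delta)>0$ such that every $1$-bounded function $f$ on $Y$ satisfies
\[
\|f\|_{\underbrace{\scriptstyle H,\dots,H}_{s},H_1,H_2}\geq\delta\quad\Longrightarrow\quad\|f\|_{H_1,H_2}\geq\delta'.
\]
\end{prop}

\begin{proof}
It suffices to treat $s=1$ and $Y=H$. Indeed, the $2^{s+2}$-th power of the norm on the left is the average of $\|\Delta_{t_1}\cdots\Delta_{t_{s-1}}f\|^8_{H,H_1,H_2}$ over $t_i\in H$ and over the cosets of $H$. If this average is bounded below, so is a positive proportion of its terms. The special case then gives a lower bound for the norm with $s-1$ copies of $H$, and we conclude by induction.

Identify $H$ with $H_1\times H_2$ and write $\|\cdot\|=\|\cdot\|_{H,H_1,H_2}$. Call a function \emph{split} if it has the form $b(x)c(y)$ with $1$-bounded $b$ on $H_1$ and $c$ on $H_2$. Let $\Lambda((f_\omega))$ be the average in (B1) for the groups $H,H_1,H_2$.

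\emph{Claim. If the eight functions $f_\omega$ are $1$-bounded and $|\Lambda|\geq\delta$, then any one of them can be replaced by a split function so that $|\Lambda|\gg_{\ell,\delta}1$.}

As a function of the chosen entry $u$, we have $\Lambda=\langle u,D\rangle=\EE u\bar D$ for some $1$-bounded $D$. By (B1), $|\langle u,D\rangle|\leq\|u\|$ for every $u$. We have $\|D\|_2\geq\delta$, so the choice $u=D$ gives $\|D\|\geq\delta^2$. By (B2),
\[
\delta^{16}\leq\|D\|^8_{H_1,H_1,H_2}=\EE_{y,y'\in H_2}\bigl\|D(\cdot,y)\overline{D(\cdot,y')}\bigr\|_{U^2(H_1)}^4.
\]
Fix $y'$ for which the average over $y$ is at least $\delta^{16}$, and put $b=D(\cdot,y')$. For $1$-bounded $v$ we have $\|v\|_{U^2}^4=\sum|\widehat v|^4\leq\|\widehat v\|_\infty$. Hence there are characters $\xi_y$ of $H_1$ and numbers $c(y)$ of modulus one such that
\[
u(x,y)=b(x)c(y)\xi_y(x)\qquad\text{satisfies}\qquad|\langle u,D\rangle|\geq\delta^{16}.
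\]

Let $\gamma>0$ be a parameter. Let $\mathcal E$ be the union of the fibres of $y\mapsto\xi_y$ that have fewer than $\gamma|H_2|$ elements, and let $\Gamma=\{(y,\xi_y):y\in\mathcal E\}\subset H_2\times\widehat{H_1}$. Applying $\Delta_{h_1}\Delta_{h_2}$ removes the phases of $b$ and $c$, so
\[
\|u1_{\mathcal E}\|^8\leq\EE_{h_1\in H_1,h_2\in H_2}\bigl|\EE_y1_{\mathcal E}(y)1_{\mathcal E}(yh_2)(\xi_{yh_2}\overline{\xi_y})(h_1)\bigr|^2.
\]
The right-hand side equals $|H_2|^{-3}$ times the number of solutions of $\gamma_1\gamma_2=\gamma_3\gamma_4$ in $\Gamma$.

Suppose that $\|u1_{\mathcal E}\|\geq\delta^{16}/2$. Since $|\Gamma|\leq|H_2|$, the Balog--Szemer\'edi--Gowers theorem \cite[\S2.5]{TV} gives $K=K(\delta)$ and $\Gamma'\subset\Gamma$ with $|\Gamma'|\geq|H_2|/K$ and $|\Gamma'\Gamma'|\leq K|\Gamma'|$. By Pl\"unnecke's inequality \cite[\S6.5]{TV}, the $(\ell+1)$-fold product set of $\Gamma'$ has at most $K^{\ell+1}|\Gamma'|$ elements. It contains
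\[
(y,\xi_y)(z,\xi_z)^\ell=(y,\xi_y\xi_z^\ell)\qquad\text{for all }(y,\xi_y),(z,\xi_z)\in\Gamma'.
\]
The $\ell$-th power map is injective on $\widehat{H_1}$. Therefore at most $K^{\ell+1}$ different characters occur in $\Gamma'$, and one of them occurs at least $K^{-\ell-2}|H_2|$ times. This is impossible if we choose $\gamma=K^{-\ell-2}$.

With this choice $|\langle u1_{\mathcal E},D\rangle|\leq\delta^{16}/2$. The function $u(1-1_{\mathcal E})$ is a sum of at most $1/\gamma$ split functions, one for each remaining fibre. One of them has inner product of modulus at least $\gamma\delta^{16}/2$ with $D$. This proves the claim.

Now start from the copies of $f$ and $\bar f$ for which $\Lambda=\|f\|^8$, and apply the claim to the seven entries $\omega\neq0$ in turn. The dual function of seven split functions is split, since the average defining it factors over $H_1$ and $H_2$. So $|\EE f(x,y)b(x)c(y)|\gg_{\ell,\delta}1$ for some $1$-bounded $b$ and $c$, and (B3) completes the proof.
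\end{proof}

\subsection{Toroidal averages}

\begin{defi}\label{def:adm}
The matrix $A$ is \emph{admissible} if for every $j$ there are distinct primes $\ell_1,\ell_2$ with the following property. Whenever $\ba_i=t\ba_j$ with $i>j$, the numerator of the reduced fraction $t$ is divisible by $\ell_1$ or $\ell_2$.
\end{defi}

A matrix as in Theorem \ref{thm:main} becomes admissible once its rows are ordered by increasing length. For each $j$ there are then at most two such fractions $t$, and they satisfy $|t|>1$.

\begin{cor}\label{cor:vN}
Let $A$ be admissible. There is $M=M(A)$ such that the following holds for every $j$. Consider Setting \textup{(C)} where $g$ is the greatest common divisor of the entries of $\ba_j$, the primes $\ell_1,\ell_2$ are those of Definition \ref{def:adm}, and $Y=\eta_jX_q^{(g)}$. If $f$ and $f_{j+1},\dots,f_k$ are $1$-bounded and $\|f\|_\DD=o(1)$, then
\begin{equation}\label{eq:vN}
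\EE_{\bm\chi\in X_q^r}f(\eta_j\bm\chi^{\ba_j})\prod_{i>j}f_i(\eta_i\bm\chi^{\ba_i})=o(1).
\end{equation}
\end{cor}

\begin{proof}
The homomorphism $\pi(\bm\chi)=\bm\chi^{\ba_j}$ maps $X_q^r$ onto $X_q^{(g)}$. For $\mathbf v\in\ZZ^r$ write $\psi^{\mathbf v}=(\psi^{v_1},\dots,\psi^{v_r})$. We require $g\ell_1\ell_2\mid M$.

Suppose that $\ba_i$ is not proportional to $\ba_j$. Choose $\mathbf v$ with $\ba_i\cdot\mathbf v=0$ and $c_i=\ba_j\cdot\mathbf v\neq0$. The $i$-th factor in \eqref{eq:vN} is invariant under the group $\{\psi^{\mathbf v}:\psi\in X_q\}$. The image of this group under $\pi$ is $X_q^{(c_i)}$, which contains $H$ if we require $c_i\ell_1\ell_2\mid M$.

For the remaining rows write $\ba_j=g\mathbf b$ and $\ba_i=g_i\mathbf b$, and choose $\mathbf v$ with $\mathbf b\cdot\mathbf v=1$. Let $Q_\nu$ be the least power of $\ell_\nu$ that does not divide $g$, so that $Q_\nu\mid M$. The group $\{\psi^{\mathbf v}:\psi\in X_{q_1},\ \psi^{Q_\nu}=1\}$ has image $H_\nu$ under $\pi$. It leaves the $i$-th factor invariant whenever $Q_\nu\mid g_i$. By admissibility each $g_i$ is divisible by $Q_1$ or $Q_2$, so we can collect these factors into two functions, one for each $\nu$.

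By (B3) on $X_q^r$, followed by (B2) on $Y$, the average in \eqref{eq:vN} has modulus at most $\|f\|_{H,\dots,H,H_1,H_2}$, with at most $k$ copies of $H$. This is $o(1)$ by \eqref{eq:dual} and Proposition \ref{prop:coprime}.
\end{proof}

\section{Reduction to hypergeometric sums}\label{s:hyp}

\begin{lem}\label{lem:katz}
Let $p$ be prime, $\kappa\neq0$, and let $\psi,\psi'\in X_p$ be non-trivial. Every Fourier coefficient of the function $\Delta_\psi\Delta_{\psi'}\varepsilon^\kappa$ on $X_p$ has modulus at most $2|\kappa|p^{-1/2}$.
\end{lem}

\begin{proof}
By conjugation we may assume $\kappa>0$. Put $N=2\kappa$. The function is $\prod_{i\leq N}\varepsilon(\chi\alpha_i)\overline{\varepsilon(\chi\beta_i)}$, where $\alpha_i\in\{\chi_0,\psi\psi'\}$ and $\beta_i\in\{\psi,\psi'\}$. Opening the Gauss sums, we find that its Fourier coefficient at $u$ is
\[
p^{-N}\sum_{\substack{x_i,y_i\in\mathbb F_p^\times\\x_1\cdots x_N=uy_1\cdots y_N}}\ \prod_{i=1}^N\alpha_i(x_i)\bar\beta_i(y_i)\,e\Bigl(\frac{x_i-y_i}p\Bigr).
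\]
No $\alpha_i$ equals any $\beta_j$. By \cite[Theorem 8.4.2]{Ka}, the sum is up to sign the trace function of a middle extension sheaf of rank $N$ and weight $2N-1$. Its modulus is therefore at most $Np^{N-1/2}$.
\end{proof}

\begin{prop}\label{prop:unifC}
Let $G$ be a fixed short weight and fix $\kappa\neq0$. Let $F$ be one of the functions
\[
D_G^+-1,\qquad\varepsilon^\kappa D_G^+,\qquad\varepsilon^\kappa D_G^-
\]
on the union of the blocks, extended by zero to $Y$. In Setting \textup{(C)} we have $\|F\|_\DD=o(1)$.
\end{prop}

\begin{proof}
By \eqref{eq:dual} it suffices to show that $\|F\|_{H_1,H_2}=o(1)$ on each block. For $D_G^+-1$ this follows from \eqref{eq:fourth} and Lemma \ref{lem:model}(3).

Let $F=\varepsilon^\kappa D_G^\pm$. For $\chi=\chi_2\prod_{p\mid q_1}\chi_p$ in the block, we have
\[
\varepsilon(\chi)=\chi_2(q_1)\varepsilon(\chi_2)\prod_{p\mid q_1}\chi_p(q^*/p)\varepsilon(\chi_p).
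\]
Two differences remove all the factors except the $\varepsilon(\chi_p)$. Hence
\[
\Delta_{\psi_1}\Delta_{\psi_2}\varepsilon^\kappa(\chi)=\prod_{p\mid q_1}\Delta_{\psi_{1,p}}\Delta_{\psi_{2,p}}\varepsilon^\kappa(\chi_p),
\]
which does not depend on $\chi_2$. We average over $\chi_2$ by \eqref{eq:fourth}. The main term there does not depend on $\chi_1$. It is bounded by H\"older's inequality and Lemma \ref{lem:model}(1), because $\ff\psi$ has the same law as $\ff$. Thus
\[
\|F\|^4_{H_1,H_2}\ll\EE_{\psi_1,\psi_2}\prod_{p\mid q_1}\bigl|\EE_{\chi_p}\Delta_{\psi_{1,p}}\Delta_{\psi_{2,p}}\varepsilon^\kappa(\chi_p)\bigr|+o(1),
\]
where $\chi_p$ runs over a coset of $X_p^{(g)}$ with at most $\ell_1\ell_2$ elements removed.

Every factor is at most $1$. The average over a full coset is a sum of $g$ Fourier coefficients, each multiplied by a number of modulus one. So by Lemma \ref{lem:katz}, the factor at $p$ is $O(p^{-1/2})=o(1)$ if $\psi_{1,p}$ and $\psi_{2,p}$ are both non-trivial. The proportion of pairs $(\psi_1,\psi_2)$ for which there is no such $p$ is at most $(2/3)^n=o(1)$.
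\end{proof}

\section{The special case of prime moduli}\label{s:prime}

In this section we prove the analogues of Corollary \ref{cor:vN} and Proposition \ref{prop:unifC} in Setting (P). The first rests on the following theorem.

\begin{thm}[{\cite[Theorem 1.1]{Al}}]\label{thm:altman}
Suppose that the polynomials $(\ba_i\cdot\mathbf x)^4$ are linearly independent. For every $\epsilon>0$ there is $\delta>0$, independent of $N$, with the following property. If the $f_i\colon\ZZ\to\CC$ are $1$-bounded and supported in $[-N,N]$, and $\min_i\|f_i\|_{U^4[-N,N]}\leq\delta$, then
\[
\Bigl|\EE_{\mathbf x\in[-N,N]^r}\prod_if_i(\ba_i\cdot\mathbf x)\Bigr|\leq\epsilon.
\]
\end{thm}

Here $\|\cdot\|_{U^4[-N,N]}$ is defined by averaging over the cubes contained in $[-N,N]$.

\begin{cor}\label{cor:vNP}
Let $A$ be as in Theorem \ref{thm:prime}. In Setting \textup{(P)}, the estimate \eqref{eq:vN} holds whenever $f$ and the $f_i$ are $1$-bounded and $\|f\|_\DD=o(1)$.
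\end{cor}

\begin{proof}
By \eqref{eq:dual} we have $\|f\|_{U^4}=o(1)$. Absorb the $\eta_i$ into the functions and identify $X_q$ with $\ZZ/(q-1)\ZZ$. Regard the functions as periodic functions on $\ZZ$, restrict them to $[-N,N]$, and let $N\to\infty$ with $q$ fixed. Their norms on $[-N,N]$ tend to their $U^4$ norms on $X_q$. The average in Theorem \ref{thm:altman} tends to the average in \eqref{eq:vN}, multiplied by a positive volume that depends only on $A$ and $j$. The corollary follows.
\end{proof}

\begin{lem}\label{lem:sparse}
Let $X$ be a finite abelian group and let $J$ be a $1$-bounded function on $X$ with $\|\widehat{\Delta_hJ}\|_\infty\leq C|X|^{-1/2}$ for all $h\neq1$. If $\widehat D$ is supported on a set $\mathcal R$, then
\[
\EE_h\|\widehat{\Delta_h(JD)}\|_\infty\leq(C+1)^{1/2}\Bigl(\frac{|\mathcal R|}{|X|}\Bigr)^{1/4}\|D\|_2^2.
\]
\end{lem}

\begin{proof}
For each $h$ choose a character $\xi_h$ and a number $c_h$ of modulus one such that $\|\widehat{\Delta_h(JD)}\|_\infty=c_h\EE_x\xi_h(x)\Delta_h(JD)(x)$. Expanding $D(xh)$ in its Fourier series, we write the left-hand side of the lemma as
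\[
\EE_x\sum_{u\in\mathcal R}\overline{J(x)D(x)}\,\widehat D(u)u(x)\,T(x,u),\qquad T(x,u)=\EE_hc_h\xi_h(x)J(xh)u(h).
\]
By Cauchy--Schwarz and Parseval this is at most $\|D\|_2^2(\EE_x\sum_{u\in\mathcal R}|T(x,u)|^2)^{1/2}$.

Expand the square with variables $h,h'$. The average over $x$ has the modulus of a Fourier coefficient of $\Delta_{h/h'}J$. Separating the terms $h=h'$, we get
\[
\EE_x\sum_{u\in\mathcal R}|T(x,u)|^2\leq\frac{|\mathcal R|}{|X|}+\frac C{|X|^{1/2}}\EE_{t\in X}\Bigl|\sum_{u\in\mathcal R}u(t)\Bigr|\leq(C+1)\Bigl(\frac{|\mathcal R|}{|X|}\Bigr)^{1/2}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:unifP}
Proposition \ref{prop:unifC} also holds in Setting \textup{(P)}.
\end{prop}

\begin{proof}
Write $\|\cdot\|_{(s)}$ for the norm $\|\cdot\|_\DD$ formed with $s$ copies of $X_q$. By Fourier expansion, $\|F\|_{(2)}\leq\|\widehat F\|_\infty$. For $s\geq3$, replace $h_s$ by the variable $xh_s$. The factors with $\omega_s=1$ then separate from the others, and Cauchy--Schwarz in $h_1,\dots,h_{s-1}$ gives $\|F\|_{(s)}^2\leq\EE_\psi\|\Delta_\psi F\|_{(s-1)}$. Hence
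\begin{equation}\label{eq:twodiff}
\|F\|_\DD^4\leq\EE_{\psi,\psi'\in X_q}\|\widehat{\Delta_\psi\Delta_{\psi'}F}\|_\infty.
\end{equation}

Let $\lambda$ be as in \eqref{eq:short}. We have $D_G^\pm(\chi_0)\ll q^{1/4}$. So we may define $F$ at $\chi_0$ by its formula, which changes $\|F\|_\DD$ by $o(1)$.

\emph{The functions $F=\varepsilon^\kappa D$ with $D=D_G^\pm$.} By \eqref{eq:second} and Lemma \ref{lem:model}(1) we have $\|D\|_2\ll1$. The sum $D$ has at most $q^{1/2-\lambda+o(1)}$ terms, so $\Delta_\psi D$ has at most $q^{1-\lambda}$ non-zero Fourier coefficients for large $q$. For $\psi\neq\chi_0$, Lemma \ref{lem:katz} allows us to apply Lemma \ref{lem:sparse} to $J=\Delta_\psi\varepsilon^\kappa$ and $\Delta_\psi D$. These $\psi$ contribute
\[
\ll q^{-\lambda/4}\,\EE_\psi\|\Delta_\psi D\|_2^2=q^{-\lambda/4}\|D\|_2^4
\]
to \eqref{eq:twodiff}. The term $\psi=\chi_0$ contributes at most $\|D\|_2^4/(q-1)$.

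\emph{The function $F=D_G^+-1$.} By \eqref{eq:short} and M\"obius inversion, $F$ is a Dirichlet polynomial supported on $q^\lambda<n<q^{1/2-\lambda}$, with coefficients $|\alpha_n|\leq\tau(n)n^{-1/2}$. It suffices to save a power of $q$ for each dyadic piece
\[
D(\chi)=\sum_{N/2<n\leq N}\alpha_n\chi(n),\qquad q^\lambda\leq N\leq2q^{1/2-\lambda},\quad N\in\ZZ.
\]
The Fourier coefficient of $\Delta_\psi\Delta_{\psi'}D$ at $u$ is
\[
r_{\psi,\psi'}(u)=\sum_{n_0n_3\equiv un_1n_2\mods q}\alpha_{n_0}\overline{\alpha_{n_1}\alpha_{n_2}}\alpha_{n_3}\,\psi(n_3)\bar\psi(n_1)\,\psi'(n_3)\bar\psi'(n_2).
\]
Let $\nu(u)=N^{-2}|\{1\leq U,V\leq N^2:U\equiv uV\mods q\}|$. Then $\nu(u)\leq1$, the sum has at most $q^{o(1)}N^2\nu(u)$ terms, and $|r_{\psi,\psi'}(u)|\leq q^{o(1)}\nu(u)$. The fourth moment bound for character sums over intervals \cite{ACZ} gives
\[
\sum_u\Bigl(\nu(u)-\frac{N^2}{q-1}\Bigr)^2=\frac1{N^4(q-1)}\sum_{\chi\neq\chi_0}\Bigl|\sum_{U\leq N^2}\chi(U)\Bigr|^4\ll q^{o(1)}.
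\]

Put $\sigma(u)=\EE_{\psi,\psi'}|r_{\psi,\psi'}(u)|^2$. Only pairs of quadruples that are proportional modulo $q$ contribute to $\sigma(u)$, and each quadruple is proportional to at most $N$ quadruples. Hence $\sigma(u)\ll q^{o(1)}/N$. Since $N^2<q$, we also have
\[
\sum_u\sigma(u)=\bigl\||D|^2\bigr\|_{U^2}^4\leq\|D\|_4^8\ll q^{o(1)}.
\]
Combining these estimates,
\[
\EE_{\psi,\psi'}\|r_{\psi,\psi'}\|_\infty^4\leq q^{o(1)}\sum_u\nu(u)^2\sigma(u)\ll q^{o(1)}\Bigl(\frac{N^4}{q^2}+\frac1N\Bigr)\ll q^{-\lambda+o(1)}.
\]
We conclude by \eqref{eq:twodiff} and H\"older's inequality.
\end{proof}

\section{Mollifiers and non-vanishing}\label{s:moll}

We now prove Theorem \ref{thm:prime} together with the following statement, which contains Theorem \ref{thm:main}.

\begin{thm}\label{thm:precise}
The conclusion of Theorem \ref{thm:main} holds for every admissible matrix $A$.
\end{thm}

For an interval $I$ of positive length put
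\[
S(I)=\{\chi\in X_q:\ L(\chi,\tfrac12)\neq0,\ \theta(\chi)\in I\}.
\]
Our main technical result is the following decomposition.

\begin{prop}[Uniformity of the mollified central value]\label{prop:moll}
Let $\beta>0$. There is $C=C(I,\beta)\geq1$ such that, in either setting and for all large $q$ in the sequence, there is a function $\Phi$ on $Y$, supported on $S(I)$, with
\[
\|\Phi\|_2\leq C,\qquad\Phi=1+F+R,\qquad\|F\|_\DD=o(1),\qquad\|R\|_2\leq\beta/4.
\]
\end{prop}

\begin{proof}
Fix a smooth even function $P\colon\RR\to[0,1]$ equal to $1$ on $[-\frac12,\frac12]$ and to $0$ outside $(-1,1)$. Let $J$ be a large integer and $\lambda_j=2^{-j-6}$. Our mollifier is
\[
W(\chi)=\frac1J\sum_{j=1}^J\ \sum_{m\geq1}\frac{\mu(m)\chi(m)}{\sqrt m}P\Bigl(\frac{\log m}{\lambda_j\LL}\Bigr).
\]
Put
\[
v_j(x)=P\Bigl(\frac{x-1/2}{4\lambda_j}\Bigr),\qquad u_j(x)=(1-v_j(x))1_{x<1/2},\qquad w_j=u_j+v_j.
\]
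These functions are smooth, $w_j$ satisfies the hypotheses of Lemma \ref{lem:afe}, and $\check w_j=u_j$. Define the weights
\[
G(x,y)=\frac1J\sum_{j=1}^Ju_j(x)P(y/\lambda_j),\qquad G_0(x,y)=\frac1J\sum_{j=1}^Jv_j(x)P(y/\lambda_j).
\]
The $j$-th term of $G$ vanishes unless $x<\frac12-2\lambda_j$ and $y<\lambda_j$. Thus $G$ is short, with $\lambda=\lambda_J/2$.

Multiply the $j$-th part of $W$ by the formula of Lemma \ref{lem:afe} for $w_j$ and sum over $j$. On each block we obtain
\[
L(\chi,\tfrac12)W(\chi)=\Psi(\chi)+D_{G_0}^+(\chi)+R_0(\chi),\qquad\Psi(\chi)=D_G^+(\chi)+i^{-t(\chi)}\varepsilon(\chi)D_G^-(\chi).
\]
Here $R_0$ collects the error terms and the contributions of the error functions $w_j'$. Its mean square is $o(1)$, by \eqref{eq:second} and Lemma \ref{lem:model}(1) applied once for each parity. The same two results bound the mean square of $\Psi$ in terms of $J$.

We next show that $D_{G_0}^+$ is small. Consider the nested rectangles
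\[
\mathcal Q_j=\{(x,y):\ |x-\tfrac12|\leq4\lambda_j,\ |y|\leq\lambda_j\}.
\]
The function $v_j(x)P(y/\lambda_j)$ equals $1$ on $\mathcal Q_{j+1}$ and $0$ outside $\mathcal Q_j$. So the gradients of these $J$ functions have disjoint supports, up to sets of measure zero. The functions are dilates of one another about the point $(\frac12,0)$, and the integral in Lemma \ref{lem:model}(2) is invariant under such dilations. Since $G_0(0,0)=0$, we get
\[
\EE_{\chi\in\mathcal B}|D_{G_0}^+(\chi)|^2=\frac{c_0}J+o(1),
\]
where $c_0$ depends only on $P$.

It remains to impose the angular restriction. Choose a continuous function $\phi$, compactly supported in the interior of $I$, with Fourier coefficients $\widehat\phi(0)=1$ and $\widehat\phi(-1)=0$. This is possible because $1$ and $e^{i\theta}$ are linearly independent on $I$. Let $\phi_0$ be a Fej\'er mean of $\phi$. On the blocks put
\[
\Phi(\chi)=\phi(\theta(\chi))L(\chi,\tfrac12)W(\chi),\qquad F(\chi)=\phi_0(\theta(\chi))\Psi(\chi)-1,
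\]
and put $\Phi=F=0$ elsewhere. Then $R=\Phi-1-F$ equals $(\phi-\phi_0)\Psi+\phi\,(D_{G_0}^++R_0)$ on the blocks, and equals $-1$ on the remaining $o(|Y|)$ characters. Choose first $J$ large, and then $\phi_0$ uniformly close to $\phi$. This gives $\|R\|_2\leq\beta/4$ and $\|\Phi\|_2\leq C(I,\beta)$ for large $q$.

Finally, $\widehat{\phi_0}(0)=1$, $\widehat{\phi_0}(-1)=0$ and $i^{-t(\chi)}=\frac{1-i}2+\frac{1+i}2\chi(-1)$. So $F$ is a fixed linear combination of the functions in Proposition \ref{prop:unifC} and of their products with $\chi(-1)$. Multiplication by an element of $\DD$ does not increase $\|\cdot\|_\DD$. Propositions \ref{prop:unifC} and \ref{prop:unifP} therefore give $\|F\|_\DD=o(1)$.
\end{proof}

The function $\Phi$ need not be bounded. We replace it by a bounded one, using the Hahn--Banach approach to transference of Gowers \cite{Go} and of Reingold, Trevisan, Tulsiani and Vadhan \cite{RTTV}.

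\begin{lem}\label{lem:dense}
Let $0<\beta<1$, let $C$ be as in Proposition \ref{prop:moll}, and put $T=(4C/\beta)^2$. There are real functions $f$ and $\tilde f$ on $Y$ with
\begin{equation}\label{eq:dense}
0\leq f\leq T1_{S(I)},\qquad0\leq\tilde f\leq1,\qquad\EE\tilde f\geq1-\beta,
\end{equation}
such that $\|f-\tilde f\|_\DD=o(1)$.
\end{lem}

\begin{proof}
Suppose not. Then there is $\delta>0$ such that, along a subsequence, $\|f-\tilde f\|_\DD>\delta$ for all pairs satisfying \eqref{eq:dense}. These pairs form a compact convex set, and $\DD$ is stable under taking real parts. By the minimax theorem there is a real $\phi\in\DD$ with $\EE(\tilde f-f)\phi>\delta$ for all such pairs.

Choose $z$ so that $\phi>z$ on a proportion at most $\beta$ of $Y$, and $\phi\geq z$ on a proportion at least $\beta$. Take $\tilde f=1_{\phi\leq z}$ and $f=T1_{S(I)}1_{\phi>0}$. With $\phi_+=\max(\phi,0)$ we obtain
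\[
\max(z,0)>\delta+T\,\EE1_{S(I)}\phi_+.
\]
In particular $z>\delta$. The function $\rho=\min(1,\phi_+/z)$ satisfies
\[
\EE\rho\geq\beta,\qquad\EE1_{S(I)}\rho^2\leq z^{-1}\EE1_{S(I)}\phi_+\leq1/T.
\]
By Cauchy--Schwarz, $|\EE\Phi\rho|\leq CT^{-1/2}=\beta/4$ and $|\EE R\rho|\leq\beta/4$. Since $\Phi=1+F+R$, we conclude that $|\EE F\rho|\geq\beta/2$.

On the other hand, $\rho$ is a bounded $\delta^{-1}$-Lipschitz function of $\phi\in[-1,1]$. Using Bernstein polynomials we approximate it uniformly within $\beta/(4C+8)$ by a polynomial in $\phi$, whose degree and coefficients are bounded in terms of $\beta,C,\delta$. All powers of $\phi$ lie in $\DD$, and $\|F\|_1\leq C+2$. Hence $|\EE F\rho|\leq\beta/4+o(1)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:precise} and \ref{thm:prime}]
For Theorem \ref{thm:precise} let $M$ be as in Corollary \ref{cor:vN}, and let $q$ run through any sequence with $\omega_M(q)\to\infty$. For Theorem \ref{thm:prime} let $q$ run through any sequence of primes tending to infinity. The characters $\eta_i$ may depend on $q$ in any way. Put
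\[
\Pi_j(\bm\chi)=\prod_{i\geq j}1_{S(I_i)}(\eta_i\bm\chi^{\ba_i}).
\]
We show by downward induction on $j$ that $\liminf\EE\,\Pi_j\geq c_j$, where $c_j>0$ depends only on $A$ and $\mathbf I$. We may take $c_{k+1}=1$.

Suppose that $c_{j+1}$ has been found. Let $g$ be the greatest common divisor of the entries of $\ba_j$, and put $\beta=c_{j+1}/(2g)$. For Theorem \ref{thm:precise} we work in Setting (C) as in Corollary \ref{cor:vN}, and for Theorem \ref{thm:prime} in Setting (P). Apply Lemma \ref{lem:dense} with $I=I_j$. Both $f$ and $\tilde f$ take values in $[0,T]$, so $(f-\tilde f)/T$ is $1$-bounded. Corollary \ref{cor:vN} or Corollary \ref{cor:vNP} gives
\[
T\,\EE\,\Pi_j\geq\EE f(\eta_j\bm\chi^{\ba_j})\Pi_{j+1}(\bm\chi)=\EE\tilde f(\eta_j\bm\chi^{\ba_j})\Pi_{j+1}(\bm\chi)+o(1).
\]
In Setting (C) the character $\eta_j\bm\chi^{\ba_j}$ is uniformly distributed on $Y$. In Setting (P) it is uniformly distributed on a coset of index at most $g$ in $Y$. In both cases the average of $1-\tilde f(\eta_j\bm\chi^{\ba_j})$ is at most $g\beta$. Therefore
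\[
T\,\EE\,\Pi_j\geq\EE\,\Pi_{j+1}-g\beta+o(1),
\]
and we may take $c_j=c_{j+1}/(2T)$.

We have $\EE\,\Pi_1=E(A;q,\mathbf I,\bm\eta)/\varphi(q)^r$. As the sequence was arbitrary, both theorems follow with $c=c_1/2$.
\end{proof}

\end{document}
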